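\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\remark}{\medskip\noindent\textbf{Remark.} }

\begin{document}

\title{Asymptotic Analysis of Edge Sampling:\\ Cut Sparsifiers Beyond the Ramanujan Bound for Every Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A cut sparsifier of a weighted graph is a reweighted subgraph that preserves the weight of every cut up to a factor $1\pm\eps$.
For a general graph on $n$ vertices, the best known size has been the $(4+o(1))n/\eps^2$ edges of Batson, Spielman and Srivastava.
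Their construction also preserves the spectrum, and no construction that does so can use fewer than $(2-o(1))n/\eps^2$ edges on all graphs.
We prove that every weighted graph has a cut sparsifier with $(4/\pi+o(1))n/\eps^2$ edges as $\eps\to0$, uniformly in the graph.
In terms of the average degree $d$, the error is $(2\sqrt{2/\pi}+o(1))/\sqrt d$, where $2\sqrt{2/\pi}=1.595\ldots$.
Chen, Shi and Trevisan obtained this constant for the complete graph and asked whether a constant below $1.6$ is possible for all graphs. Our theorem answers their question.
The proof replaces the error of independent edge sampling by its Gaussian limit and chooses the sampling probabilities from the limiting variances.
This controls all cuts up to an additive term, which a minimax argument then removes at a negligible cost in edges.
\end{abstract}

\noindent
{\it Keywords:} cut sparsification, importance sampling, Gaussian comparison, leverage scores, Ramanujan bound

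\section{Introduction}

Graph sparsification replaces a graph by a small weighted sample of its edges.
Let $G=(V,E,w)$ be a simple undirected graph with $n$ vertices and positive edge weights.
For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one endpoint in $S$.
A vector of weights $\tilde w\in[0,\infty)^E$ is an \emph{$\eps$-cut sparsifier} of $G$ if
\begin{equation}\label{eq:def}
|\tilde w(\partial S)-w(\partial S)|\le \eps\, w(\partial S)\qquad\text{for all } S\subseteq V,
\end{equation}
where $w(\partial S)=\sum_{e\in\partial S}w_e$. Its edges are those with $\tilde w_e>0$.
The notion is due to \citet{BK96}, and the basic construction is the following.

\begin{itemize}
\item \textbf{Step 1: Sampling.} Keep each edge $e$ independently with probability $p_e$. Let $x_e\in\{0,1\}$ record the outcome.
\item \textbf{Step 2: Reweighting.} Give $e$ the weight $w_ex_e/p_e$, so that every cut is estimated without bias.
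\end{itemize}

\noindent
This is row sampling applied to the incidence matrix of $G$. With probabilities proportional to the leverage scores of that matrix, it needs $O(n\log n/\eps^2)$ edges \citep{SS11}.
By a deterministic method, \citet{BSS12} reduced the size to $(4+o(1))n/\eps^2$.
The order $n/\eps^2$ is optimal \citep{ACK16}, so what remains is the constant.

It is customary to express the constant through the error attainable at average degree $d$.
The bound of \citet{BSS12} is then $(2\sqrt2+o(1))/\sqrt d$. It holds in the stronger spectral sense, in which the whole Laplacian quadratic form is preserved.
For spectral sparsifiers one cannot go below the \emph{Ramanujan bound} $(2-o(1))/\sqrt d$ \citep{ST18}.
\citet{CST22} discovered that cuts are easier, at least on the complete graph, where a random regular graph has cut error $(2\sqrt{2/\pi}+o(1))/\sqrt d$.
They asked whether every graph has a cut sparsifier with error below $1.6/\sqrt d$, and they noted that no approach was known even for improving on $2\sqrt2/\sqrt d$.

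Our approach to this question resembles the one that \citet{MZXMM20} used for subsampled least squares.
Instead of applying a concentration inequality to an inverse-probability weighted sum, they derived its Gaussian limit and chose the sampling probabilities from the limiting variance.
A limit retains the constants that a tail bound loses.

Two obstacles arise for cuts.
The first is that the limit must describe the worst of $2^n$ cuts in a graph without symmetry.
The second is that such a limit is accurate only up to a small multiple of the total weight, whereas \eqref{eq:def} demands relative accuracy on every cut, however light.
Independent sampling does not have that accuracy: with $O(n/\eps^2)$ edges it isolates some vertices of a large complete graph.

\subsection{Main Results and Contributions}

Our main result, Theorem~\ref{thm:main}, is that every weighted graph has an $\eps$-cut sparsifier with
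\[
\Big(\frac4\pi+o(1)\Big)\frac{n}{\eps^2}
\]
edges, where $o(1)\to0$ as $\eps\to0$ and does not depend on the graph. The proof has three parts.

\paragraph{The Gaussian limit.}
After a correction of the vertex degrees, the sampling error of all cuts is dominated by a sum of independent Gaussian variables, one for each vertex.
This gives the constant $\sqrt{2/\pi}$ up to an additive error (Theorem~\ref{thm:add}).

\paragraph{Sampling probabilities.}
The limit requires that each vertex be allotted a share of the edge weights proportional to its own standard deviation.
Probabilities with this property exist in every graph (Proposition~\ref{prop:bal}). They are in general not proportional to the leverage scores.

\paragraph{From additive to relative error.}
An additive error can be removed by undoing the sampling on a small amount of weight (Proposition~\ref{prop:repair}).
This yields sparsifiers for graphs with controlled degrees and weights (Theorem~\ref{thm:bounded}), and a contraction argument extends them to all graphs.

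\subsection{Related Work}

Linear-size sparsifiers have been obtained by semidefinite programming \citep{LS17} and by discrepancy methods \citep{RR20,JRT24,Vau26}.
These works give faster algorithms or new proofs with size $O(n/\eps^2)$.
To our knowledge, the constant of \citet{BSS12} has remained the best published one for general graphs, for cuts as well as for spectra.

The closest work is \citet{CST22}.
They treat large cuts of the complete graph with the spin glass comparison of \citet{DMS17} and \citet{JS21}, evaluated at its replica-symmetric bound, and they treat small cuts with martingale inequalities.
Our Theorem~\ref{thm:add} extends the replica-symmetric bound to arbitrary variance profiles.
Small cuts need no separate treatment here, because Proposition~\ref{prop:repair} applies to any graph.

Several ingredients are borrowed.
The passage to Gaussian variables is Lindeberg's method in the form of \citet{Cha06}, which \citet{DMS17} applied to cuts.
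That a matrix of small Frobenius norm produces few distinct local averages is familiar from mean-field theory \citep{BM17}.
Degree-preserving sparsification appears in \citet{CGP18}, and sparsification with additive error in \citet{BST19}.
The proof of Proposition~\ref{prop:repair} uses the classical fact that $\rho\mapsto1-e^{-\rho}$ maps $\ell_1$ metrics to $\ell_1$ metrics \citep{DL97}.
Separating weights into bands and contracting the heavier bands is a standard device; see, for example, \citet{KP12}.

\subsection{Outline}

Section~\ref{sec:def} defines the error criteria.
Section~\ref{sec:results} states the results and compares our sampling probabilities with leverage scores.
Section~\ref{sec:conclusion} lists what remains open.
The Appendix contains all proofs.

\section{Excess Error and Allocations: Technical Definitions}\label{sec:def}

Throughout, $\lambda=\sqrt{2/\pi}$ is the mean absolute value of a standard normal variable.
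The letter $C$ denotes absolute constants, and subscripts on $C$ indicate dependence on parameters.
The weighted degree of $u$ is $d_u=\sum_v w_{uv}$. Products of vectors in $\R^E$ are taken entrywise.

For an error vector $Y\in\R^E$ and a tolerance $U\in[0,\infty)^E$, the \emph{excess error} is
\[
\Exc(Y;U)=\max_{S\subseteq V}\big\{|Y(\partial S)|-U(\partial S)\big\}.
\]
It is nonnegative, since $S$ may be empty. Condition~\eqref{eq:def} says that $\Exc(\tilde w-w;\eps w)=0$.

An \emph{allocation} assigns two numbers $\omega_{uv},\omega_{vu}\ge0$ to each edge $uv$. We regard $\omega_{uv}$ as the part of the edge's tolerance that belongs to $u$, and we set $\omega_{uv}=0$ for non-edges. Write
\begin{equation}\label{eq:alloc}
k_u=\sum_v\omega_{uv},\qquad M_{uv}=\frac{\omega_{uv}}{k_u},\qquad b_{uv}=\omega_{uv}+\omega_{vu},
\end{equation}
with $M_{uv}=0$ when $k_u=0$.

Finally, let $L$ be the Laplacian of $G$ and let $R_{uv}=(\mathbf e_u-\mathbf e_v)^TL^+(\mathbf e_u-\mathbf e_v)$ be the effective resistance of the edge $uv$.
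The leverage scores $w_eR_e$ sum to the rank of $L$, which is less than $n$.

\section{Sampling Methods for Cut Sparsification}\label{sec:results}

We first bound the excess error of sampling and choose the probabilities. We then remove the excess.

\subsection{Additive Error: The Gaussian Limit}

Let $N_e$ be the sampling error on edge $e$, and let $D_u=\sum_vN_{uv}$ be the resulting error in the degree of $u$.
We subtract $D_u$ from the edges at $u$, in the proportions $M_{uv}$.
The next theorem bounds what is left. It is proved in Appendix~\ref{app:add}.

\begin{thm}[\textbf{Additive error}]\label{thm:add}
Let $0<\alpha\le1$ and $\kappa>0$. Suppose that an allocation and random variables $(N_e)_{e\in E}$ satisfy the following conditions.
\begin{itemize}
\item \textit{(A1)[Allocation condition].} $k_u\le\kappa$ for every $u$, and $\sum_{u,v}\omega_{uv}^2\le8\alpha\kappa^2n$.
\item \textit{(A2)[Sampling condition].} The $N_e$ are independent with mean zero, $|N_e|\le\alpha^2\kappa$, and
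\[
\Var(N_{uv})\le\alpha^2\min\{k_u\omega_{uv},\,k_v\omega_{vu}\}.
\]
\end{itemize}
Put $Y_{uv}=N_{uv}-M_{uv}D_u-M_{vu}D_v$. Then
\[
\E\,\Exc(Y;\lambda\alpha b)\le C\alpha^{7/6}\kappa n .
\]
\end{thm}

\remark
The degree errors have standard deviation at most $\alpha k_u$, so the natural size of the largest cut error is $\alpha\kappa n$.
The excess is smaller by a factor $\alpha^{1/6}$, for every $n$.

\remark
The correction is essential for the constant.
If the neighbors of $u$ have average sign $m_u$ with respect to a cut, the correction multiplies the variance at $u$ by $1-m_u^2$.

\paragraph{Choosing the probabilities.}
For $N_e=w_e(x_e/p_e-1)$ the variance is at most $w_e^2/p_e$.
Condition (A2) therefore suggests an allocation with $b=w$ and $k_u\omega_{uv}=k_v\omega_{vu}$, together with probabilities for which $w_e^2/p_e$ is $\alpha^2$ times this common value.
Such an allocation always exists; the proof is in Appendix~\ref{app:bal}.

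\begin{prop}\label{prop:bal}
If $G$ has no isolated vertex, there are numbers $k_u\in[d_{\min}/2,\,d_{\max}/2]$ such that
\begin{equation}\label{eq:fixed}
k_u=\sum_v\omega_{uv},\qquad\text{where}\quad \omega_{uv}=w_{uv}\frac{k_v}{k_u+k_v}.
\end{equation}
Define the balanced scores
\[
a_{uv}=w_{uv}\Big(\frac1{k_u}+\frac1{k_v}\Big).
\]
Then $\omega_{uv}+\omega_{vu}=w_{uv}$, $\ k_u\omega_{uv}=k_v\omega_{vu}=w_{uv}^2/a_{uv}$, $\ k_u\le d_u$, and $\sum_ea_e\le2n$.
\end{prop}

\remark
We sample with $p_e=\min\{1,a_e/\alpha^2\}$. The expected number of edges is at most $2n/\alpha^2$, and the relative error suggested by Theorem~\ref{thm:add} is $\eps=\lambda\alpha$.
The constant $4/\pi$ is $2\lambda^2$.

\subsection{Relative Error: Sparsifiers for All Graphs}

The next statement is deterministic and makes no assumption on the graph. It is proved in Appendix~\ref{app:repair}.

\begin{prop}\label{prop:repair}
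Let $Y\in\R^E$ and $U,c\in[0,\infty)^E$. There is $t\in[0,1]^E$ such that
\[
\Exc\big((1-t)Y;\,U+c\big)=0\qquad\text{and}\qquad \sum_ec_et_e\le2\,\Exc(Y;U).
\]
\end{prop}

\remark
The number $t_e$ is the fraction of the error on $e$ that is undone.
We take $c$ to be a small multiple of $\alpha w$. By Theorem~\ref{thm:add}, the weight that is restored is then a vanishing fraction of $\kappa n$, and it can be sparsified separately with few edges.

\medskip
Theorem~\ref{thm:add} measures the excess on the scale of the largest $k_u$, so it has to be applied to one range of values of $k_u$ at a time.
The following theorem covers graphs with few such ranges. It is proved in Appendix~\ref{app:bounded}.

\begin{thm}[\textbf{Bounded degrees and weights}]\label{thm:bounded}
For $0<\eta\le1/10$ and $K\ge1$ there is $\alpha_0(\eta,K)>0$ with the following property.
Let $0<\alpha<\alpha_0$, and let $G$ satisfy these conditions.
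\begin{itemize}
\item \textit{(B1)[Degree condition].} Every vertex has at most $K/\alpha^2$ incident edges.
\item \textit{(B2)[Weight condition].} $w_{\max}/w_{\min}\le\alpha^{-K}$.
\end{itemize}
Then $G$ has a $(\lambda+5\eta)\alpha$-cut sparsifier with at most $(2+C\eta)(n-1)/\alpha^2$ edges.
\end{thm}

Both conditions can be removed without changing the leading constant, as we show in Appendix~\ref{app:main}.

\begin{thm}[\textbf{All graphs}]\label{thm:main}
For every $\theta>0$ there is $\eps_0(\theta)>0$ such that, for $0<\eps<\eps_0$, every weighted graph on $n$ vertices has an $\eps$-cut sparsifier with at most
\[
\Big(\frac4\pi+\theta\Big)\frac n{\eps^2}
\]
edges.
\end{thm}

\remark
Equivalently, every weighted graph has a cut sparsifier with at most $dn/2$ edges and error $(2\sqrt{2/\pi}+o(1))/\sqrt d$ as $d\to\infty$.
For all sufficiently large $d$ this is below $1.6/\sqrt d$.

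\remark
Together with the lower bound of \citet{ST18}, Theorem~\ref{thm:main} separates cut sparsification from spectral sparsification in the worst case over all graphs. Table~\ref{tab} lists the constants.

\begin{table}[t]
\centering\small
\begin{tabular}{lllcc}
\hline\hline
Source & Graphs & Statement & $\eps\sqrt d$ & Edges$/(n/\eps^2)$\\
\hline
\citet{BSS12} & all & spectral and cut, upper & $2\sqrt2$ & $4$\\
\citet{ST18} & high-girth expanders & spectral, lower & $2$ & $2$\\
\citet{CST22} & complete & cut, upper & $2\sqrt{2/\pi}$ & $4/\pi$\\
Theorem~\ref{thm:main} & all & cut, upper & $2\sqrt{2/\pi}$ & $4/\pi$\\
\hline
\end{tabular}
\caption{Leading constants for sparsifiers with error $1\pm\eps$ and average degree $d$.}\label{tab}
\end{table}

\subsection{Relationship to Leverage Scores}

Two examples show how the balanced scores differ from the leverage scores.

\medskip\noindent
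\textbf{Example 1: Equal weighted degrees.}
If every vertex has weighted degree $d_0$, then $k_u=d_0/2$ solves \eqref{eq:fixed} and $a_e=4w_e/d_0$.
The scores sum to exactly $2n$. On a large complete graph they are about twice the leverage scores.

\medskip\noindent
\textbf{Example 2: Complete bipartite graphs.}
For unit weights and sides of sizes $n_1$ and $n_2$, equation \eqref{eq:fixed} has a solution that is constant on each side, and it gives
\[
a_e=\big(n_1^{-1/2}+n_2^{-1/2}\big)^2 .
\]
The leverage score is $1/n_1+1/n_2-1/(n_1n_2)$.
Thus the balanced score adds the square roots of the contributions of the two endpoints, while the leverage score essentially adds the contributions themselves.
For large sides, the ratio of the two scores is close to $2$ when $n_1=n_2$ and close to $1$ when $n_1\ll n_2$.

\section{Conclusion}\label{sec:conclusion}

The Gaussian limit of edge sampling determines a constant that every graph attains, once the additive error of the limit has been removed.
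The resulting cut sparsifiers are smaller than those of \citet{BSS12} by a factor tending to $\pi$.

Two questions remain.
First, our proof is an existence proof: Proposition~\ref{prop:repair} solves a linear program with a constraint for every cut, and we give no polynomial-time algorithm.
Second, we do not claim that $4/\pi$ is optimal.
For random regular sparsifiers of the complete graph, \citet{CST22} expect the error constant to be $1.5264\ldots$, the value given by the Parisi formula. We do not know whether every graph attains that value.

\appendix

\section{Proofs of the Main Results}

\subsection{Notation and Technical Preliminaries}

Besides Brouwer's fixed point theorem and the minimax theorem, we use four published results.

\medskip\noindent
\textbf{Row selection} \citep{CNW16}.
{\it Let $A$ be a real matrix with $\|A\|\le1$ and $\|A\|_F^2\le\ell$, where $\ell\ge1$, and let $0<\gamma<1$.
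There is a diagonal matrix $Q$ with at most $C\ell/\gamma^2$ nonzero entries such that $\|A^TQ^2A-A^TA\|\le\gamma$.}

\medskip\noindent
\textbf{Sudakov--Fernique inequality} \citep{Vit00,AT07}.
{\it Let $(X_i)$ and $(X_i')$ be finite Gaussian families with $\E X_i=\E X_i'$ and $\Var(X_i-X_j)\le\Var(X_i'-X_j')$ for all $i,j$. Then $\E\max_iX_i\le\E\max_iX_i'$.}

\medskip\noindent
\textbf{Sudakov minoration} \citep{BLM13}.
{\it If $z_1,\dots,z_H\in\R^n$ have pairwise distances at least $r$ and $g$ is a standard Gaussian vector, then $r\sqrt{\log H}\le C\,\E\max_i\langle g,z_i\rangle$.}

\medskip\noindent
\textbf{Maxima of Lipschitz functions} \citep{BLM13}.
{\it If $f_1,\dots,f_H$ are $\ell$-Lipschitz and $g$ is a standard Gaussian vector, then $\E\max_if_i(g)\le\max_i\E f_i(g)+\ell\sqrt{2\log H}$.}

\medskip
The first lemma is the source of the constant $\lambda$.

\begin{lem}\label{lem:scalar}
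If $g$ is standard normal and $|m|\le1$, then $\E\big|\sqrt{1-m^2}\,g+\lambda m\big|\le\lambda$.
\end{lem}

\begin{proof}
The case $|m|=1$ is clear. Let $f(x)=\E|g+x|$. By scaling and symmetry, it suffices to show that $f(x)^2\le\lambda^2+x^2$ for $x\ge0$.
Let $\varphi$ and $\Phi$ be the standard normal density and distribution function.

We have $f(0)=\lambda$, $f'(0)=0$ and $f''=2\varphi\le\lambda$. Hence $f(x)\le\lambda(1+x^2/2)$, and for $x\le1$,
\[
f(x)^2\le\lambda^2+\tfrac54\lambda^2x^2\le\lambda^2+x^2 .
\]
For $x\ge1$, write $f(x)=x+z$ with $z=2\{\varphi(x)-x(1-\Phi(x))\}\ge0$.
The bound $1-\Phi(x)\ge x\varphi(x)/(1+x^2)$ gives $z\le2\varphi(x)/(1+x^2)$. So both $z$ and $xz$ are at most $\varphi(1)<1/4$.
Therefore $f(x)^2-x^2=2xz+z^2<9/16<\lambda^2$.
\end{proof}

The next two lemmas are used to sparsify the weight that is left over after sampling.

\begin{lem}\label{lem:light}
Let $r\in\R^E$ satisfy $0\le r\le2w$ and $\sum_er_eR_e\le\ell$, where $\ell\ge1$, and let $0<\gamma<1$.
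There is $\tilde r\in[0,\infty)^E$ with at most $C\ell/\gamma^2$ nonzero entries such that $\Exc(\tilde r-r;\gamma w)=0$.
\end{lem}

\begin{proof}
Let $A$ have rows $\sqrt{r_{uv}/2}\,(\mathbf e_u-\mathbf e_v)^T(L^+)^{1/2}$. Then $\|A\|\le1$ and $\|A\|_F^2\le\ell$.
Apply row selection with accuracy $\gamma/2$ and put $\tilde r_e=Q_{ee}^2r_e$.
Evaluate the quadratic forms at $L^{1/2}\mathbf 1_S$, whose squared norm is $w(\partial S)$.
\end{proof}

\begin{lem}\label{lem:flat}
Suppose that $w_{uv}\le\alpha\min\{d_u,d_v\}$ for every edge. Then for every $t\in[0,1]^E$,
\[
\sum_et_ew_eR_e\le\sum_{uv\in E}t_{uv}w_{uv}\Big(\frac1{d_u}+\frac1{d_v}\Big)+\alpha n .
\]
\end{lem}

\begin{proof}
We may delete isolated vertices. Put $q_{uv}=1/d_u+1/d_v$, so that $\sum_ew_eq_e=n$.
The vector $z=\mathbf e_u/d_u-\mathbf e_v/d_v$ satisfies $z_u-z_v=q_{uv}$ and
\[
z^TLz=q_{uv}+\frac{2w_{uv}}{d_ud_v}\le(1+\alpha)q_{uv}.
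\]
Since $(z_u-z_v)^2\le R_{uv}\,z^TLz$, we get $R_{uv}\ge q_{uv}/(1+\alpha)$.
The numbers $w_e\{R_e-q_e/(1+\alpha)\}$ are thus nonnegative, and their sum is at most $n-n/(1+\alpha)\le\alpha n$. The claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:add}}\label{app:add}

Encode a set $S$ by $\sigma\in\{-1,1\}^V$, and let $m(\sigma)=M\sigma\in[-1,1]^V$. Define
\begin{gather*}
y_{uv}(\sigma)=1+\sigma_u\sigma_v-\sigma_um_u(\sigma)-\sigma_vm_v(\sigma),\\
F(\sigma)=\sum_eN_ey_e(\sigma),\qquad
B(\sigma)=\sum_uk_u\{1-\sigma_um_u(\sigma)\}.
\end{gather*}
An edge $uv$ lies in $\partial S$ exactly when $(1-\sigma_u\sigma_v)/2=1$. If $k_u=0$, then (A2) forces $N_e=0$ on all edges at $u$. Hence
\[
2Y(\partial S)=\sum_{uv\in E}N_{uv}(1-\sigma_u\sigma_v)-\sum_uD_u\{1-\sigma_um_u(\sigma)\}=-F(\sigma),
\qquad 2b(\partial S)=B(\sigma).
\]
Both $\max_\sigma(F-\lambda\alpha B)$ and $\max_\sigma(-F-\lambda\alpha B)$ are nonnegative, as $S=\emptyset$ shows. So the excess is at most their sum.
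Since $-N$ also satisfies (A2), it suffices to prove that
\begin{equation}\label{eq:goal}
\E\max_\sigma\{F(\sigma)-\lambda\alpha B(\sigma)\}\le C\alpha^{7/6}\kappa n .
\end{equation}
We will use the bounds
\begin{equation}\label{eq:basic}
|y_e(\sigma)|\le4,\qquad \Var(D_u)\le\alpha^2k_u^2,\qquad\sum_e\Var(N_e)\le\alpha^2\kappa^2n .
\end{equation}

\paragraph{Step 1: Passage to the Gaussian limit.}
For $\beta>0$ and $z\in\R^E$, let
\[
\Psi(z)=\frac1\beta\log\sum_\sigma\exp\Big\{\beta\Big(\sum_ez_ey_e(\sigma)-\lambda\alpha B(\sigma)\Big)\Big\}.
\]
The value $\Psi(N)$ exceeds the maximum in \eqref{eq:goal} by an amount between $0$ and $n/\beta$.
The derivative $\partial^3\Psi/\partial z_e^3$ is $\beta^2$ times the third central moment of $y_e$ under a probability measure on $\sigma$. Its absolute value is therefore at most $C\beta^2$.

Replace the $N_e$, one at a time, by independent centered Gaussian variables with the same variances.
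The third absolute moments of $N_e$ and of its replacement are at most $C\alpha^2\kappa\Var(N_e)$.
By Taylor's formula and \eqref{eq:basic}, $\E\Psi$ changes by at most $C\beta^2\alpha^4\kappa^3n$ in total.
With $\beta=\alpha^{-4/3}/\kappa$, the left side of \eqref{eq:goal} changes by at most $C\alpha^{4/3}\kappa n$.
From now on the $N_e$ are Gaussian, with the variance bounds of (A2).

\paragraph{Step 2: Fixing the local averages.}
Let $\Omega=(\omega_{uv})$, so that $(\Omega\sigma)_u=k_um_u(\sigma)$, and let $\delta=\alpha^{1/3}$.
Choose a maximal subset of $\{\Omega\sigma\}$ with pairwise distances at least $\delta\kappa\sqrt n$, and let $H$ be its size.
For a standard Gaussian vector $g$,
\[
\E\max_\sigma\langle g,\Omega\sigma\rangle=\E\|\Omega^Tg\|_1\le\sqrt n\,\|\Omega\|_F\le\sqrt{8\alpha}\,\kappa n .
\]
Sudakov minoration gives $\log H\le C\alpha n/\delta^2=C\alpha^{1/3}n$.
By maximality, the cube splits into $H$ classes, each with a center $\sigma^0$ such that every $\sigma$ in the class satisfies
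\begin{equation}\label{eq:class}
\|\Omega(\sigma-\sigma^0)\|_2\le\delta\kappa\sqrt n,\qquad\|\Omega(\sigma-\sigma^0)\|_1\le\delta\kappa n .
\end{equation}
By \eqref{eq:basic}, the maximum of $F-\lambda\alpha B$ over one class is a $4\alpha\kappa\sqrt n$-Lipschitz function of the standardized Gaussian variables.
Taking the maximum over classes therefore adds at most
$4\alpha\kappa\sqrt{2n\log H}\le C\alpha^{7/6}\kappa n$ to the largest expectation.
It remains to prove \eqref{eq:goal} with $\sigma$ restricted to one class.

Fix a class and put $\mu=m(\sigma^0)$. Define $F^0$ and $B^0$ like $F$ and $B$, with $\mu$ in place of $m(\sigma)$. On the class, $|B-B^0|\le\delta\kappa n$ and
\[
|F-F^0|\le\sum_u|D_u|\,|m_u(\sigma)-\mu_u|\le\Big(\sum_{u:k_u>0}\frac{D_u^2}{k_u^2}\Big)^{1/2}\delta\kappa\sqrt n .
\]
The last expression does not depend on $\sigma$, and its mean is at most $\alpha\delta\kappa n$.
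So we may replace $(F,B)$ by $(F^0,B^0)$ at a cost of $2\alpha^{4/3}\kappa n$.

\paragraph{Step 3: Comparison with independent variables.}
Let $\sigma,\sigma'$ belong to the class, and put $\Delta=\sigma-\sigma'$ and $s=(\sigma+\sigma')/2$.
The coefficient of $N_{uv}$ in $F^0(\sigma)-F^0(\sigma')$ is
\[
\zeta_{uv}=\Delta_u(s_v-\mu_u)+\Delta_v(s_u-\mu_v).
\]
For each ordered pair define
\[
\psi_{uv}=\tfrac12(\sigma_v-\mu_u)^2+\tfrac12(\sigma_v'-\mu_u)^2=(s_v-\mu_u)^2+\tfrac14\Delta_v^2 .
\]
We claim that
\begin{equation}\label{eq:edge}
\zeta_{uv}^2\le\Delta_u^2\psi_{uv}+\Delta_v^2\psi_{vu}.
\end{equation}
This is an equality if $\Delta_u=0$ or $\Delta_v=0$.
Otherwise $|\Delta_u|=|\Delta_v|=2$ and $s_u=s_v=0$. The left side is then at most $4(|\mu_u|+|\mu_v|)^2$, and the right side equals $4(\mu_u^2+\mu_v^2)+8$. This proves \eqref{eq:edge}.

Next,
\[
\sum_v\omega_{uv}(\sigma_v-\mu_u)^2=k_u(1-\mu_u^2)+2\mu_u\big(\Omega(\sigma^0-\sigma)\big)_u ,
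\]
and likewise for $\sigma'$. Apply the bound $\Var(N_{uv})\le\alpha^2k_u\omega_{uv}$ to the first term of \eqref{eq:edge}, and the symmetric bound to the second. With \eqref{eq:class} and $k_u\Delta_u^2\le4\kappa$, this gives
\begin{align*}
\Var\{F^0(\sigma)-F^0(\sigma')\}
&\le\alpha^2\sum_uk_u\Delta_u^2\sum_v\omega_{uv}\psi_{uv}\\
&\le\alpha^2\sum_uk_u^2(1-\mu_u^2)\Delta_u^2+8\alpha^2\delta\kappa^2n .
\end{align*}
Let $(g_u)$ and $(\xi_\sigma)$ be independent standard normal variables, and set
\[
F'(\sigma)=\alpha\sum_uk_u\sqrt{1-\mu_u^2}\,g_u\sigma_u+2\alpha\kappa\sqrt{\delta n}\,\xi_\sigma .
\]
For $\sigma\ne\sigma'$, the variance of $F'(\sigma)-F'(\sigma')$ equals the bound just obtained.
Apply the Sudakov--Fernique inequality to $F^0-\lambda\alpha B^0$ and $F'-\lambda\alpha B^0$, and then enlarge the class to the whole cube. The maximization separates over the vertices, and we obtain
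\[
\E\max_{\sigma\in\text{class}}(F^0-\lambda\alpha B^0)
\le\alpha\sum_uk_u\Big(\E\big|\sqrt{1-\mu_u^2}\,g_u+\lambda\mu_u\big|-\lambda\Big)
+2\alpha\kappa\sqrt{\delta n}\,\sqrt{2n\log2}.
\]
The sum is nonpositive by Lemma~\ref{lem:scalar}, and the last term is at most $C\alpha^{7/6}\kappa n$. This proves \eqref{eq:goal}. \qed

\subsection{Proof of Proposition~\ref{prop:bal}}\label{app:bal}

Let $I=[d_{\min}/2,d_{\max}/2]$. For $k\in I^V$, let $\Gamma_u(k)$ be the unique positive solution $z$ of
\[
z=\sum_vw_{uv}\frac{k_v}{z+k_v}.
\]
The right side decreases in $z$. At $z=d_{\min}/2$ it is at least $d_u/2\ge z$, and at $z=d_{\max}/2$ it is at most $d_u/2\le z$.
Hence $\Gamma$ maps $I^V$ continuously into itself, and a fixed point solves \eqref{eq:fixed}.

The two identities and the bound $k_u\le d_u$ follow directly from the definitions. Finally,
\[
n=\sum_u\sum_v\frac{\omega_{uv}}{k_u}
=\sum_{uv\in E}w_{uv}\frac{k_u^2+k_v^2}{k_uk_v(k_u+k_v)}
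\ge\frac12\sum_{uv\in E}w_{uv}\frac{k_u+k_v}{k_uk_v}=\frac12\sum_ea_e .\qquad\qed
\]

\subsection{Proof of Proposition~\ref{prop:repair}}\label{app:repair}

Let $\tau=\Exc(Y;U)$. If $\tau=0$, take $t=0$. Otherwise let
\[
\mathcal T=\Big\{t\in[0,1]^E:\sum_ec_et_e\le2\tau\Big\}.
\]
We need a point of the compact convex set $\mathcal T$ that satisfies two affine inequalities for each $S$.
By the minimax theorem, it suffices to satisfy each convex combination of these inequalities separately.
Such a combination is given by nonnegative numbers $\pi^+(S)$ and $\pi^-(S)$. With $\rho_e^\pm=\sum_{S:\,e\in\partial S}\pi^\pm(S)$, what we must show is
\begin{equation}\label{eq:dual}
\min_{t\in\mathcal T}\ \sum_e(1-t_e)Y_e(\rho_e^+-\rho_e^-)\le\sum_e(U_e+c_e)(\rho_e^++\rho_e^-).
\end{equation}

Fix $\nu>0$ and let $f(z)=(1-e^{-2\nu z})/(2\nu)$, so that $f(z)\le z$.
Independently for each $S$, take a Poisson number of copies of $S$ with mean $\nu\pi^+(S)$. Let $S^*$ be the symmetric difference of all the copies.
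The number of copies that cut $e$ is Poisson with mean $\nu\rho_e^+$, and $e\in\partial S^*$ exactly when this number is odd. Therefore
\[
\Pr(e\in\partial S^*)=\tfrac12\big(1-e^{-2\nu\rho^+_e}\big)=\nu f(\rho_e^+).
\]
Take expectations in $Y(\partial S^*)\le U(\partial S^*)+\tau$ and divide by $\nu$. Do the same for $\pi^-$ with $-Y$ in place of $Y$, and add. The result is
\begin{equation}\label{eq:xor}
\sum_eY_e\{f(\rho_e^+)-f(\rho_e^-)\}\le\sum_eU_e(\rho_e^++\rho_e^-)+\frac{2\tau}\nu .
\end{equation}
Define
\[
t_e=1-\int_0^1\exp\big\{-2\nu\big(z\rho_e^++(1-z)\rho_e^-\big)\big\}\,dz .
\]
Then $t_e\in[0,1]$, $\ t_e\le\nu(\rho_e^++\rho_e^-)$, and $f(\rho_e^+)-f(\rho_e^-)=(1-t_e)(\rho_e^+-\rho_e^-)$.

Let $P=\sum_ec_e(\rho_e^++\rho_e^-)$. If $P>0$, choose $\nu=2\tau/P$. Then $t\in\mathcal T$, and \eqref{eq:xor} gives \eqref{eq:dual}.
If $P=0$, then $t\in\mathcal T$ for every $\nu$, and \eqref{eq:dual} follows by letting $\nu\to\infty$. \qed

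\subsection{Proof of Theorem~\ref{thm:bounded}}\label{app:bounded}

Throughout, $\alpha$ is sufficiently small in terms of $\eta$ and $K$.
If $n\le\eta^{-3}$, keep all edges; there are at most $n(n-1)/2\le(n-1)/\alpha^2$.
So assume $n>\eta^{-3}$. It then suffices to prove the size bound with $n$ in place of $n-1$.

\paragraph{Step 1: Setting aside heavy edges.}
As long as some edge $uv$ has $w_{uv}>\alpha d_u$ in the current graph, remove it and charge it to $u$.
When $u$ is first charged, its degree is below $w_{\max}/\alpha$. Each charge multiplies its degree by at most $1-\alpha$, and just before any charge the degree is at least $w_{\min}$.
By (B2), $u$ is charged at most $1+(K+1)\alpha^{-1}\log(1/\alpha)\le\eta/\alpha^2$ times.

The removed edges enter the sparsifier with their original weights. They cause no error, and there are at most $\eta n/\alpha^2$ of them.
From now on $G$ denotes the remaining graph, which we may assume has an edge. It satisfies (B1), (B2), and $w_{uv}\le\alpha\min\{d_u,d_v\}$.
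Isolated vertices play no further role, and $n$ remains an upper bound on the number of the others.

Take $k_u$, $\omega_{uv}$ and $a_e$ from Proposition~\ref{prop:bal}. Let $M_{uv}=\omega_{uv}/k_u$ and $p_e=\min\{1,a_e/\alpha^2\}$.
Each row of $M$ sums to one, and $M_{uv}\le w_{uv}/k_u\le\alpha d_u/k_u$. Hence
\begin{equation}\label{eq:Mflat}
\sum_{u,v}M_{uv}^2\le\alpha\sum_u\frac{d_u}{k_u}=\alpha\sum_ea_e\le2\alpha n .
\end{equation}

\paragraph{Step 2: Separating the scales.}
Let $\Lambda=\eta^{-2}$ and $J=\lceil\eta^{-3}\rceil$. The \emph{level} of $u$ is $\lfloor\log_\Lambda k_u\rfloor$.
By averaging, there is a residue $i_0$ modulo $J$ such that the set $E_{\rm gap}$ of edges with an endpoint of level congruent to $i_0$ satisfies
\begin{equation}\label{eq:gap}
\sum_{e\in E_{\rm gap}}a_e\le\frac{4n}J\le4\eta^3n .
\end{equation}
Put $\kappa_j=\Lambda^{i_0+jJ}$. The vertices of the other levels form the blocks
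\[
V_j=\{u:\ \kappa_j\Lambda^{1-J}\le k_u<\kappa_j\}.
\]
We use only the nonempty blocks. Since $d_{\max}/d_{\min}\le K\alpha^{-K-2}$, there are at most $C_K\log(1/\alpha)$ of them. For $u\in V_i$,
\begin{equation}\label{eq:geom}
\sum_{j<i}\kappa_j\le2\kappa_{i-1}\le2\eta^2k_u .
\end{equation}

Let $E_j$ consist of the edges $e\notin E_{\rm gap}$ with $p_e<1$ whose endpoint with the smaller value of $k$ lies in $V_j$.
Draw independent Bernoulli variables $x_e$ with means $p_e$. Let $N^j_e=w_e(x_e/p_e-1)$ on $E_j$, and $N^j_e=0$ elsewhere.
For $e\in E_j$ we have $w_e/a_e\le\kappa_j$ and $a_e<\alpha^2$. Therefore
\begin{equation}\label{eq:Nj}
w_e\le\alpha^2\kappa_j,\qquad|N^j_e|\le\frac{w_e}{p_e}\le\alpha^2\kappa_j,\qquad
\Var(N_e^j)\le\alpha^2\frac{w_e^2}{a_e}\le\alpha^2\kappa_jw_e .
\end{equation}

\paragraph{Step 3: An allocation for each scale.}
For each edge $uv$, in each of its two orientations, define
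\[
\omega^j_{uv}=
\begin{cases}
\omega_{uv}, & u\in V_j,\\
\eta^{-1}\kappa_jM_{uv}+\eta\,w_{uv}\mathbf 1\{uv\in E_j\}, & u\in V_i\text{ for some }i>j,\\
0,&\text{otherwise.}
\end{cases}
\]
Let $k^j$, $M^j$ and $b^j$ be the quantities \eqref{eq:alloc} for this allocation.
We check (A1) and (A2) for $\omega^j$ and $N^j$, with $\kappa=(\eta^{-1}+K)\kappa_j$.

By (B1) and \eqref{eq:Nj}, $k_u^j\le\kappa$ for every $u$. Also
$\sum_{e\in E_j}w_e^2\le\alpha^2\kappa_j^2\sum_ea_e\le2\alpha^2\kappa_j^2n$. Together with \eqref{eq:Mflat}, this gives
\[
\sum_{u,v}(\omega^j_{uv})^2\le2\eta^{-2}\kappa_j^2\sum_{u,v}M_{uv}^2+2\eta^2\sum_{e\in E_j}w_e^2\le8\alpha\kappa^2n,
\]
which proves (A1). For (A2), let $u$ be either endpoint of an edge $e=uv\in E_j$.
If $u\in V_j$, then $k_u^j\omega_{uv}^j=w_e^2/a_e$.
Otherwise $u$ lies in a higher block, so $k_u^j\ge\kappa_j/\eta$ and $\omega^j_{uv}\ge\eta w_e$, and hence $k_u^j\omega^j_{uv}\ge\kappa_jw_e$.
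In both cases \eqref{eq:Nj} gives the required variance bound.

The allocations use little more than the available weight.
By \eqref{eq:geom}, the terms $\eta^{-1}\kappa_jM_{uv}$ sum over $j$ to at most $2\eta\,\omega_{uv}$.
The term $\eta w_{uv}$ occurs for at most one $j$ and one endpoint of each edge. Thus
\begin{equation}\label{eq:budget}
\sum_jb^j\le(1+3\eta)w\le2w .
\end{equation}

\paragraph{Step 4: Bounding and removing the excess.}
Let $D_u^j=\sum_vN^j_{uv}$, and let $\hat D_u^j$ be the point of $[-\eta^3k_u^j,\eta^3k_u^j]$ nearest to $D_u^j$. Define
\[
Z^j_{uv}=M^j_{uv}\hat D^j_u+M^j_{vu}\hat D^j_v,\qquad Y^j=N^j-Z^j,\qquad\tau_j=\Exc(Y^j;\lambda\alpha b^j).
\]
Then $|Z^j|\le\eta^3b^j$ entrywise.
Using $\hat D^j$ in place of $D^j$ changes the error of any cut by at most $\sum_u|D_u^j-\hat D_u^j|$.
When $k_u^j>0$ we have $|D_u^j-\hat D_u^j|\le(D_u^j)^2/(4\eta^3k_u^j)$, and otherwise $D^j_u=0$. So this sum has mean at most $\alpha^2\kappa n/(4\eta^3)$.
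Theorem~\ref{thm:add} now gives $\E\tau_j\le C_{\eta,K}\,\alpha^{7/6}\kappa_jn$, and therefore
\[
\E\sum_j\frac{4\Lambda^J\tau_j}{\eta\alpha\kappa_j}\le C_{\eta,K}\,\alpha^{1/6}\log(1/\alpha)\,n\le\frac{\eta^4n}4 .
\]
Also $\E\sum_ex_e\le2n/\alpha^2$. Consider the two events
\begin{equation}\label{eq:events}
\sum_ex_e\le(1+\eta)\frac{2n}{\alpha^2},\qquad\qquad\sum_j\frac{4\Lambda^J\tau_j}{\eta\alpha\kappa_j}\le\eta^3n .
\end{equation}
By Markov's inequality, the first has probability at least $\eta/2$, and the second fails with probability at most $\eta/4$. Fix an outcome in which both hold.

Apply Proposition~\ref{prop:repair} to $Y^j$, with $U=\lambda\alpha b^j$ and $c=\eta\alpha w\mathbf 1_{E_j}$. Call the resulting vector $t^j$.
On $E_j$ we have $a_e\le2\Lambda^Jw_e/\kappa_j$, so \eqref{eq:events} gives
\begin{equation}\label{eq:cost}
\sum_j\sum_{e\in E_j}t^j_ea_e\le\sum_j\frac{2\Lambda^J}{\kappa_j}\cdot\frac{2\tau_j}{\eta\alpha}\le\eta^3n .
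\end{equation}
Define
\[
w'=(1+2\eta^3)w+\sum_j(1-t^j)Y^j .
\]
The sets $E_j$ are disjoint. So Proposition~\ref{prop:repair} and \eqref{eq:budget} show that, for every $S$,
\begin{equation}\label{eq:wprime}
\big|w'(\partial S)-(1+2\eta^3)w(\partial S)\big|\le\{(1+3\eta)\lambda+\eta\}\,\alpha\,w(\partial S).
\end{equation}

\paragraph{Step 5: Sparsifying what is left over.}
Let $t_e=t_e^j$ on $E_j$ and $t_e=1$ on $E_{\rm gap}$. On the remaining edges, where $p_e=x_e=1$, let $t_e=0$.
Then $w'=h+r$, where
\[
h_e=(1-t_e)\frac{w_ex_e}{p_e},\qquad r_e=(2\eta^3+t_e)w_e-\sum_j(1-t^j_e)Z^j_e .
\]
The vector $h$ is nonnegative, and by \eqref{eq:events} it has at most $(1+\eta)2n/\alpha^2$ nonzero entries.
By \eqref{eq:budget}, $\sum_j|Z^j|\le2\eta^3w$. Hence $0\le r\le(4\eta^3+t)w\le2w$.
Lemma~\ref{lem:flat}, the bound $k_u\le d_u$, \eqref{eq:gap} and \eqref{eq:cost} give
\[
\sum_er_eR_e\le4\eta^3n+\sum_et_ea_e+\alpha n\le10\eta^3n .
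\]
Apply Lemma~\ref{lem:light} with $\ell=10\eta^3n\ge1$ and $\gamma=\eta\alpha$. The resulting vector $\tilde r$ has at most $C\eta n/\alpha^2$ nonzero entries.
By \eqref{eq:wprime}, the weights $(h+\tilde r)/(1+2\eta^3)$ form a $(\lambda+5\eta)\alpha$-cut sparsifier.
Together with the edges from Step~1, it has at most $(2+C\eta)n/\alpha^2$ edges. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

Fix $0<\eta\le1/10$, and let $\alpha$ be sufficiently small in terms of $\eta$.
Lemma~\ref{lem:light}, with $r=w$, $\ell=n$ and $\gamma=\eta\alpha$, gives an $\eta\alpha$-cut sparsifier with $m_0\le Cn/(\eta\alpha)^2$ edges.
We work with this graph, denote its weights by $w$, and account for its error at the end.

\paragraph{Step 1: Bands.}
Let
\[
T=\lceil\eta^{-3}\alpha^{-2}\rceil,\qquad \Lambda=\frac{16T}{\eta\alpha},\qquad J=\lceil\eta^{-3}\rceil .
\]
The level of an edge is $\lfloor\log_\Lambda w_e\rfloor$. Some residue class of levels modulo $J$ contains at most $m_0/J\le C\eta n/\alpha^2$ edges. Keep these edges with their weights.

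The other edges form bands of $J-1$ consecutive levels. List the nonempty bands as $F_1,F_2,\dots$, from heaviest to lightest, and write $F_{<j}=\bigcup_{i<j}F_i$.
The weights in $F_j$ lie in an interval $[W_j\Lambda^{1-J},W_j)$, where $W_{j+1}\le W_j\Lambda^{-J}$. Consequently
\begin{equation}\label{eq:bands}
\sum_{j>i}W_j\le\frac{2w_f}\Lambda\qquad\text{for every }f\in F_i .
\end{equation}

\paragraph{Step 2: Contraction.}
Fix $j$ and take a spanning forest of $(V,F_{<j})$, counting isolated vertices as trees.
For each tree, take a closed walk that traverses each of its edges twice.
List the half-edges of $F_j$ located in the tree, in the order in which the walk first visits their vertices.
Cut this list into consecutive \emph{groups} of $T$ half-edges, the last group possibly being smaller.
To each group attach the segment of the walk from its first half-edge to its last.
Different segments share no step of the walk, so each forest edge lies in at most two segments.

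Let $H_j$ be the graph whose vertices are the groups, in which each edge of $F_j$ joins the groups of its two half-edges.
Delete loops, and merge parallel edges by adding their weights.
Each vertex of $H_j$ has at most $T$ edges, and the ratio of any two weights is at most $T\Lambda^J$.
For small $\alpha$ we have $T\le\alpha^{-3}$ and $\Lambda\le\alpha^{-4}$. So (B1) and (B2) hold with $K=4J+3$, which depends only on $\eta$.

Apply Theorem~\ref{thm:bounded} to every connected component of $H_j$, with error $\eps'=(\lambda+5\eta)\alpha\le1$.
Place the new weight of each retained edge of $H_j$ on one of the edges of $F_j$ that it represents.
Together with the edges kept in Step~1, this defines $\tilde w$.

\paragraph{Step 3: The number of edges.}
Let $\rk$ denote the number of vertices minus the number of connected components.
Identify, one pair at a time, the groups that belong to the same tree.
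There are at most $2|F_j|/T$ identifications, and each lowers the rank by at most one.
Up to loops, parallel edges and isolated vertices, the result is $F_j$ with the components of $F_{<j}$ contracted. Hence
\[
\rk(H_j)\le\rk(V,F_{<j+1})-\rk(V,F_{<j})+\frac{2|F_j|}T .
\]
Summing over $j$ gives $\sum_j\rk(H_j)\le n+2m_0/T\le(1+C\eta)n$.
By Theorem~\ref{thm:bounded} and Step~1, $\tilde w$ has at most $(2+C\eta)n/\alpha^2$ edges.

\paragraph{Step 4: The error.}
Fix $S\subseteq V$. Call a group \emph{split} if it has half-edges both inside and outside $S$, and let $s_j$ be the number of split groups of band $j$.
The segment of a split group contains an edge of $\partial S$, so $s_j\le2|F_{<j}\cap\partial S|$.

Let $S'$ be the set of groups whose first half-edge lies in $S$.
An edge of $F_j$ that touches no split group lies in $\partial S$ exactly when its two groups are separated by $S'$.
The edges touching one group have total weight at most $TW_j$ under $w$.
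Under $\tilde w$ their total weight is at most $2TW_j$, because the sparsifier of $H_j$ preserves the cut around a single vertex.
Thus $w(F_j\cap\partial S)$ is within $TW_js_j$ of the weight of $\partial S'$ in $H_j$, and $\tilde w(F_j\cap\partial S)$ is within $2TW_js_j$ of its weight in the sparsifier of $H_j$. It follows that
\[
\big|\tilde w(F_j\cap\partial S)-w(F_j\cap\partial S)\big|\le\eps'\,w(F_j\cap\partial S)+4TW_js_j .
\]
By \eqref{eq:bands},
\[
\sum_j4TW_js_j\le8T\sum_i\ \sum_{f\in F_i\cap\partial S}\ \sum_{j>i}W_j\le\frac{16T}\Lambda\,w(\partial S)=\eta\alpha\,w(\partial S).
\]
So $\tilde w$ is a $(\lambda+6\eta)\alpha$-cut sparsifier of the graph we have been working with.
Including the initial error $\eta\alpha$, it is a $(\lambda+8\eta)\alpha$-cut sparsifier of $G$.

Finally, take $\alpha=\eps/(\lambda+8\eta)$. The number of edges is at most
\[
(2+C\eta)(\lambda+8\eta)^2\,\frac n{\eps^2}.
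\]
Since $2\lambda^2=4/\pi$, the theorem follows by choosing $\eta$ small in terms of $\theta$, and then $\eps_0$ small in terms of $\eta$. \qed

\end{document}
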